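\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title{Expansion of positivity for anisotropic parabolic equations: the optimal gap and the failure of continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study doubly nonlinear equations with measurable coefficients and ellipticity ratio $\Lambda$, modelled on
\[u_t-\sum_{i=1}^N\big(u^{(m_i-1)(p_i-1)}|u_{x_i}|^{p_i-2}u_{x_i}\big)_{x_i}=0 .\]
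In the degenerate and supercritical singular ranges, we prove expansion of positivity whenever the numbers $m_i(p_i-1)$ differ by at most $c/\Lambda$, however small the initial positivity set is. Counterexamples show that the order $1/\Lambda$ is optimal. In the remaining singular range a higher power of $1/\Lambda$ suffices. Finally, we find the exact condition on the $p_i$ under which all bounded solutions of the anisotropic $p$-Laplace equation with measurable coefficients are continuous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A layered or fibrous medium may conduct according to a different law in each direction. The basic models are the anisotropic porous medium and $p$-Laplace equations,
\[u_t=\sum_i(u^{m_i-1}u_{x_i})_{x_i},\qquad u_t=\sum_i(|u_{x_i}|^{p_i-2}u_{x_i})_{x_i}.\]
For the second one, Harnack inequalities are known in explicit ranges of exponents \cite{CMV,BK}, and bounded stationary solutions are Lipschitz if all $p_i\ge2$ \cite{BB}. Much less is known once measurable coefficients are inserted.

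Let $N\ge2$, $p_i>1$, $m_i>0$ and $m=\min_i m_i$. In $\Omega_T=\Omega\times(0,T)$, with $\Omega\subset\R^N$ open, we consider the class of equations of Ciani, Henriques, Savchenko and Skrypnik \cite{CHSS},
\begin{equation}\label{eq}
u_t-\sum_{i}\big(a_i(x,t,u,Du)\big)_{x_i}=0 .
\end{equation}
The $a_i$ are Carath\'eodory functions which, for some $0<K_1\le K_2$, satisfy
\begin{equation}\label{str}
\sum_i a_i\,(u^m)_{x_i}\ge K_1W,\qquad |a_i|\le K_2\,u^{\frac{(m_i-m)(p_i-1)}{p_i}}W^{1-\frac1{p_i}},\qquad
W:=\sum_j u^{(m_j-m)(p_j-1)}|(u^m)_{x_j}|^{p_j}.
\end{equation}

\begin{definition}
A function $0\le u\in C(0,T;L^1_{loc}(\Omega))$ is a local weak super-solution if $(u^m)_{x_i}\in L^{p_i}_{loc}(\Omega_T)$ and $a_i\in L^{p_i'}_{loc}(\Omega_T)$ for all $i$, and
\[\iint\Big(-u\varphi_t+\sum_ia_i\varphi_{x_i}\Big)\,dx\,dt\ge0\qquad\text{for all } 0\le\varphi\in C_c^\infty(\Omega_T).\]
It is a solution if equality always holds.
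\end{definition}

Put $\lambda_i=m_i(p_i-1)$. Let $\lambda_\pm$ and $p_\pm$ be the largest and smallest of the $\lambda_i$ and of the $p_i$, and let $p$ be the harmonic mean of the $p_i$. Set
\[\Lambda=\frac{K_2}{K_1},\qquad K^k_r(y)=\Big\{x:\ |x_i-y_i|<\big(r^{p_+}k^{\lambda_i-\lambda_+}\big)^{1/p_i}\text{ for all }i\Big\}.\]
Expansion of positivity is the statement that the information
\begin{equation}\label{hyp}
|K^k_r(y)\cap[u(\cdot,s)\ge k]|\ge\alpha_0|K^k_r(y)|
\end{equation}
forces a pointwise bound $u\ge k/C_*$ at later times. The isotropic theory is in \cite{DGV08,DGV12}, and the case $\lambda_i\equiv1$ is in \cite{CGS}. For $\lambda_+\neq1$ the property is proved in \cite[Theorems 3.1 and 3.4]{CHSS} under the restriction $\lambda_+-\lambda_-\le p_-/(N\ln C_*)$. That threshold is qualitative, and it tends to zero with $\alpha_0$. We ask how large the gap may be, and whether it needs to be restricted at all.

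\subsection{The Results}
The \emph{data} are $N,p_i,m_i,K_1,K_2$.

\begin{theorem}\label{T1}
There is $c>0$, depending only on $N$, the $p_i$ and $\lambda_+$, with the following property. Assume
\begin{equation}\label{gap}
\lambda_+-\lambda_-\le\epsilon_*:=\begin{cases}c\,\Lambda^{-1}&\text{if }\lambda_+>1-p/N,\\ c\,\Lambda^{-p_-/(p_--1)}&\text{if }\lambda_+\le1-p/N.\end{cases}
\end{equation}
Then for every $\alpha_0\in(0,1)$ there are $C_*,L>1$ and $B>0$, depending only on the data and $\alpha_0$, such that every super-solution obeying \eqref{hyp} satisfies
\[u(\cdot,t)\ge \frac k{C_*}\quad\text{a.e. in }K^{k/C_*}_{2r}(y),\qquad\text{for all}\quad s+Br^{p_+}k^{1-\lambda_+}\le t\le s+2Br^{p_+}k^{1-\lambda_+},\]
provided $K^k_{Lr}(y)\times[s,s+2Br^{p_+}k^{1-\lambda_+}]\subset\Omega_T$. If $\lambda_+<1$, one can take $2B<1$. If $\lambda_+>1-p/N$, one can take $C_*=C\alpha_0^{-d}$ with $C,d$ depending only on the data.
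\end{theorem}

Thus the gap is independent of $\alpha_0$ and explicit in $\Lambda$, and $\lambda_+=1$ is included. The room needed around $K_r^k(y)$, which the statements in \cite{CHSS} leave implicit, is discussed in Remark \ref{room}. The next result shows that the restriction cannot be removed. As in \cite{CHSS}, it assumes $p<N$.

\begin{theorem}\label{T2}
Let $p<N$ and $\lambda_-<\lambda_+$. There is $\Lambda_0$, depending only on $N$ and the exponents, such that for $\Lambda\ge\Lambda_0$ the conclusion of Theorem \ref{T1} is false for every $\alpha_0\in(0,1)$. It fails even for positive time-independent super-solutions in $\R^N$, and even with $K^{k/C_*}_{r}$ in place of $K^{k/C_*}_{2r}$. If $\lambda_-\ge\lambda_+/2$, one can take $\Lambda_0=\gamma/(\lambda_+-\lambda_-)$, with $\gamma$ depending only on $N$, the $p_i$ and $\lambda_+$.
\end{theorem}

So, for $p<N$, expansion of positivity holds for all ellipticity ratios if and only if $\lambda_1=\dots=\lambda_N$, and the first line of \eqref{gap} is optimal up to the value of $c$. For $\lambda_+\le1-p/N$ we do not determine the optimal power of $\Lambda$. A related dependence on ellipticity was found for non-divergence elliptic equations in \cite{BK}.

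The main use of expansion of positivity is to prove continuity. For stationary solutions we settle this question. Taking $m_i\equiv1$ gives
\begin{equation}\label{ell}
\sum_i\big(a_i(x,u,Du)\big)_{x_i}=0,\qquad \sum_ia_iu_{x_i}\ge K_1\sum_j|u_{x_j}|^{p_j},\qquad|a_i|\le K_2\Big(\sum_j|u_{x_j}|^{p_j}\Big)^{1-\frac1{p_i}}.
\end{equation}

\begin{theorem}\label{T3}
Let $\displaystyle Q_*=\frac1{p_-}+\sum_{i:\ p_i>p_-}\frac1{p_i}$.
\begin{enumerate}
\item[(a)] If $Q_*\le1$, every locally bounded weak solution of \eqref{ell} is locally H\"older continuous.
\item[(b)] If $Q_*>1$, there are measurable $b_i$ on $(-1,1)^N$, bounded between positive constants, such that
\[\sum_i\big(b_i(x)|u_{x_i}|^{p_i-2}u_{x_i}\big)_{x_i}=0\]
has a weak solution $1\le u\le5$ with no representative continuous at the origin.
\end{enumerate}
\end{theorem}

For example, continuity holds for the exponents $(2,2,3)$, and fails for $(2,3,3)$ and for $(2,2+\epsilon,2+\epsilon)$ with $0<\epsilon<2$. The solution in (b) is bounded away from zero, so it also solves an equation \eqref{eq}--\eqref{str} for \emph{any} choice of the $m_i$. In particular, solutions of the anisotropic Trudinger equation with measurable coefficients need not be continuous. The constant coefficient question raised in \cite{CGS} is not affected.

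H\"older continuity for \eqref{ell} was known when $p_+-p_-$ is small in terms of the data \cite{DGV16}. It was also known for two-exponent equations in which the distinguished direction enters as $u_{xx}$, with no coefficient \cite{LS,LSV}. Part (b) shows that neither restriction can simply be dropped. The case $p_1=\dots=p_{N-1}<p_N$ is studied in \cite{PRV}, and part (a) covers it when $1/p_1+1/p_N\le1$. That result is quoted in \cite[Table 1]{A} for all $1<p_1<p_N$; by (b), it cannot hold for general measurable coefficients when $1/p_1+1/p_N>1$. The classical counterexample \cite{G} is of a different kind, being unbounded.

\subsection{The Method}
We keep the exponential shift of \cite{DGV08}, but do not sum over dyadic levels. We follow a single number $Y\in[0,1]$, which measures how far $u$ falls short of a decreasing level on a moving cube. Diffusion drives $Y$ to zero at a rate $1/\Lambda$, while keeping the cube intrinsic costs a rate $\lambda_+-\lambda_-$. Comparing the two gives \eqref{gap}. In the counterexamples we prescribe the level sets of $u$ first and then find the flux by scaling. Convex integration makes the coefficients diagonal.

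\section{Notation, functional setting and auxiliary results}

\subsection{Notation}
We write $Q=\sum_i1/p_i=N/p$. Constants $\gamma$ depend only on $N$, the $p_i$ and $\lambda_+$, while constants $C$ may depend on all the data. In estimates with $\gamma$ we assume $\lambda_-\ge\lambda_+/2$, so that $1/\gamma\le m\le\gamma$.

\subsection{Functional setting}
The space $W^{1,\vec p}$ consists of the $f\in W^{1,1}$ with $f_{x_i}\in L^{p_i}$. The \emph{energy} of $f$ is $\sum_i\int|f_{x_i}|^{p_i}$. Rescaling time, we assume $K_1=1$ and $K_2=\Lambda$. The flux $a=(a_i)$ vanishes a.e. on $[u=0]$. On $[u>0]$, conditions \eqref{str} read
\begin{equation}\label{log}
a\cdot D\log u^m\ge\E,\qquad|a_i|\le\Lambda u^{\lambda_i/p_i}\E^{1-1/p_i},\qquad \E:=u^{-m}W=\sum_ju^{\lambda_j}|(\log u^m)_{x_j}|^{p_j}.
\end{equation}
They are unchanged if $u$, $t$ and $x_i$ are measured in the units $k$, $\theta$ and $(\theta k^{\lambda_i-1})^{1/p_i}$, for any $k,\theta>0$.

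\subsection{Auxiliary results}
Here $u$ is a super-solution. The first lemma uses the convexity argument of Alt and Luckhaus \cite{AL}.

\begin{lemma}\label{ent}
Let $\varphi(\kappa,x,t)\ge0$ be a Lipschitz, piecewise $C^1$ function of $(\kappa^m,x,t)$, for $\kappa\ge0$ and $t\in[t_1,t_2]\subset(0,T)$. Suppose that it vanishes for large $\kappa$ and for $x$ outside a compact subset of $\Omega$, and that $\varphi_\kappa<0$ where $\kappa\varphi>0$. Let $G(\kappa,x,t)=\int_\kappa^\infty\varphi(\kappa',x,t)\,d\kappa'$. Then, evaluating $G$, $\varphi$ and their partial derivatives at $\kappa=u$,
\[\int G\,dx\Big|_{t_1}^{t_2}+\frac1{2m}\iint_{[u\varphi>0]}|u\varphi_\kappa|\,\E\le\iint G_t+\gamma\sum_i\Lambda^{p_i}\iint_{[u\varphi>0]}\frac{u^{\lambda_i}|\varphi_{x_i}|^{p_i}}{|u\varphi_\kappa|^{p_i-1}}.\]
\end{lemma}

\begin{proof}
First multiply $\varphi$ by a cutoff in time. Put $\eta=\varphi(u,x,t)$ and test with $h^{-1}\int_t^{t+h}\eta$, which is admissible by density. Since $G$ is convex in $\kappa$, the time term is
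\[\iint\frac{u(t)-u(t-h)}h\,\eta(t)\le\iint\frac{G(u(t-h),x,t)-G(u(t),x,t)}h=\iint\frac{G(u(t),x,t+h)-G(u(t),x,t)}h .\]
Letting $h\to0$ and removing the cutoff gives $\int G\,dx|_{t_1}^{t_2}\le\iint(G_t+a\cdot D\eta)$. On $[u\varphi>0]$, \eqref{log} yields
\[a\cdot D\eta\le-\frac1m|u\varphi_\kappa|\E+\Lambda\sum_iu^{\lambda_i/p_i}\E^{1-1/p_i}|\varphi_{x_i}|,\]
and elsewhere $a\cdot D\eta=0$ a.e. Young's inequality concludes the proof.
\end{proof}

Take $\varphi=(l-\kappa^m)_+\zeta^{p_+}$, with $0<l\le1$ and a cutoff $0\le\zeta\le1$. Since $\lambda_i\ge m(p_i-1)$, we obtain the energy estimate
\begin{equation}\label{en}
\int g_l(u)\zeta^{p_+}dx\Big|_{t_1}^{t_2}+\frac12\iint_{[u^m<l]}W\zeta^{p_+}\le C\iint_{[u^m<l]}\Big(|\zeta_t|+\sum_i|\zeta_{x_i}|^{p_i}\Big),\qquad g_l(u)=\int_u^\infty(l-\kappa^m)_+d\kappa .
\end{equation}
The next lemma is a backward version of \cite[Lemma 2.4]{CHSS}.

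\begin{lemma}\label{DG}
There is $\nu>0$, depending only on the data, with the following property. Let $P$ be a box with half-sides $(\theta k^{\lambda_i-1})^{1/p_i}$, and let $\mathcal C=P\times(t_0-\theta,t_0]\Subset\Omega_T$. If $|\mathcal C\cap[u<k]|\le\nu|\mathcal C|$, then $u(\cdot,t_0)\ge2^{-1/m}k$ a.e. in the concentric box $\frac12P$.
\end{lemma}

\begin{proof}
Scale to $k=\theta=1$. Let $l_j=\frac12+2^{-j-1}$, and let $\mathcal C_j$ be $\mathcal C$ shrunk by the factor $l_j$ about the centre of its top. Let $\zeta_j$ be a standard cutoff between $\mathcal C_{j+1}$ and $\mathcal C_j$. Put $A_j=\mathcal C_j\cap[u^m<l_j]$ and $f_j=\min\{(l_j-u^m)_+,\frac14\}\zeta_j^{p_+}$. Where $u^m\ge\frac14$ we have $|Du^m|\le C(1+W)$. Hence \eqref{en} gives
\[\sup_t\int f_j^2\,dx+\iint|Df_j|\le C^{j+1}|A_j| .\]
By the H\"older and Sobolev inequalities, $\iint f_j^{1+2/N}\le C(\sup_t\int f_j^2)^{1/N}\iint|Df_j|$. As $f_j\ge2^{-j-2}$ on $A_{j+1}$, we get $|A_{j+1}|\le C^{j+1}|A_j|^{1+1/N}$. So $|A_j|\to0$ if $\nu$ is small. The bound extends to $t=t_0$ by continuity in $L^1$.
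\end{proof}

\section{Expansion of Positivity}

We prove Theorem \ref{T1}. By scaling, $k=r=1$ and $(y,s)=(0,0)$. We distinguish the cases
\[\text{(D)}\ \ \lambda_+>1,\qquad\text{(S1)}\ \ 1-1/Q<\lambda_+\le1,\qquad\text{(S2)}\ \ \lambda_+\le1-1/Q,\]
and put $\iota=1$ in (S2) and $\iota=0$ otherwise. We take $c$ so small that $\epsilon_*\le\lambda_+/2$ and, if $\lambda_+\ne1$, that $\epsilon_*\le|\lambda_+-1|/2$.

\subsection{A weighted deficit}
In (D) and (S2) let $\beta_i=0$ and $\sigma=\frac12$. In (S1) let $\beta_i=(1-\lambda_i)/p_i$ and $\sigma=\frac14(3+(1-\lambda_+)Q)$. For small $c$ we have, in all cases, $\sum_i\beta_i+1/\gamma\le\sigma\le1-1/\gamma$. Define
\[\ell(z)=\max_i\beta_i^{-1}\log(1+\beta_i|z_i|),\qquad\rho=c_\rho e^{-\sigma\ell},\qquad\int_{\R^N}\rho=1,\]
where the $i$-th term means $|z_i|$ if $\beta_i=0$. The set $[\ell<h]$ is a box of volume between $(2h)^N$ and $(2h)^Ne^{h\sum\beta_i}$, so $1/\gamma\le c_\rho\le\gamma$. Also
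\[|\ell_{z_i}|\le e^{-\beta_i\ell},\qquad 1+\beta_i|z_i|\le e^{\beta_i\ell}.\]

\begin{lemma}\label{poi}
There is $h_0\le\gamma$ such that, for $h\ge h_0$ and $f\in W^{1,1}([\ell<h])$ with mean $f_0$ over $[\ell<h_0]$,
\[\int_{[\ell<h]}|f-f_0|\rho\le\gamma\sum_i\int_{[\ell<h]}|f_{z_i}|e^{\beta_i\ell}\rho .\]
\end{lemma}

\begin{proof}
We use a Lyapunov field, in the spirit of \cite{BBCG}. Let $h_0=2N/(\sigma-\sum\beta_i)$ and
\[V_i=\rho\,\big(\beta_iz_i+\max\{-1,\min\{1,z_i/h_0\}\}\big).\]
Then $|V_i|\le e^{\beta_i\ell}\rho$ and $\dv V\le\rho$. Where $\ell>h_0$, the index $j$ realising the maximum in $\ell$ has $|z_j|>h_0$. There $\dv V\le(\sum\beta_i+N/h_0-\sigma)\rho\le-\rho/\gamma$. Since $V$ points out of the box $[\ell<h]$,
\[\frac1\gamma\int_{[h_0<\ell<h]}|f-f_0|\rho\le\int_{[\ell<h_0]}|f-f_0|\rho+\sum_i\int_{[\ell<h]}|V_i||f_{z_i}| .\]
Now apply the usual Poincar\'e inequality on $[\ell<h_0]$.
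\end{proof}

Define a probability density on $(0,\infty)\times\R^N$ by $\phi(s,z)=\dfrac{\rho(z)}{\psi(z)}\chi(S)$, where $S=s/\psi(z)$ and
\[\psi=1,\ \ \chi(S)=\log_+\frac1S\quad\text{in (D), (S2)};\qquad\psi=e^{-\ell},\ \ \chi(S)=\frac{c_\sigma S^{\sigma-1}}{(1+S)^{2}}\quad\text{in (S1)}.\]
Here $c_\sigma$ makes $\int_0^\infty\chi=1$. In (S1), $\phi$ is a multiple of $s^{\sigma-1}(1+se^\ell)^{-2}$. In all cases $\phi$ is non-increasing in $s$ and in each $|z_i|$. Moreover $s\phi=\rho S\chi(S)$, and $S\chi(S)$ vanishes at $0$ and at $\infty$. With $\Gamma(S)=\int_S^\infty\chi$, one checks directly that
\begin{equation}\label{chi}
\Gamma\le\gamma S\chi\ \text{ for }S\ge\tfrac14,\qquad1-\Gamma\le\gamma S\chi\ \text{ for }S\le\tfrac12,\qquad S\chi,\ |S\chi'|\ge1/\gamma\ \text{ for }\tfrac14\le S\le\tfrac12 .
\end{equation}
The key property is that, where $\phi>0$,
\begin{equation}\label{err}
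\mathcal R_i(s,z):=s^{\lambda_i}|\phi_{z_i}|^{p_i}|s\phi_s|^{1-p_i}\le\gamma\big(s\phi+\iota\rho\,\Gamma(S)\big).
\end{equation}
Indeed, in (D) and (S2) we have $\mathcal R_i\le\rho s^{\lambda_i}\log^{p_i}(1/s)$. In (D) this is at most $\gamma s\phi$, because $\lambda_i-1\ge1/\gamma$. In (S2) it is at most $\gamma s\phi$ for $s\ge\frac14$, and at most $\gamma\rho\Gamma(s)$ for $s\le\frac14$. In (S1) we have $|s\phi_s|\ge(1-\sigma)\phi$ and $|\phi_{z_i}|\le2\phi\min\{S,1\}e^{-\beta_i\ell}$. Hence $\mathcal R_i\le\gamma s\phi\,S^{\lambda_i-1}\min\{S,1\}^{p_i}\le\gamma s\phi$.

The \emph{deficit} of a measurable function $U\ge0$ on $\R^N$ is
\[\Y[U]=\int_{\R^N}\int_{U(z)}^\infty\phi\,ds\,dz=\int_{\R^N}\rho\,\Gamma(U/\psi)\,dz\in[0,1].\]
To localise it, put $s_\eps=(s^m+\eps)^{1/m}$ and $\phi^\eps(s,z)=(\phi(s_\eps,z)-\eps)_+$. Define $\Y_\eps$ with $\phi^\eps$ in place of $\phi$. The function $\phi^\eps$ is Lipschitz in $(s^m,z)$, has bounded support and the same monotonicity as $\phi$, and increases to $\phi$ as $\eps\downarrow0$.

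We write $o(1)$ for quantities that tend to zero with $\eps$, \emph{uniformly in $U$}. Thus $0\le\Y-\Y_\eps\le o(1)$. Furthermore,
\begin{equation}\label{unif}
\int_{\R^N}\sup_{s}\Big(|s_\eps\phi(s_\eps,z)-s\phi(s,z)|+|s\phi^\eps(s,z)-s\phi(s,z)|\Big)dz=o(1).
\end{equation}
To see this, note that the supremum is at most $\gamma\rho(z)$, and that it tends to zero for each $z$ by uniform continuity and Dini's theorem. Finally, where $\phi^\eps>0$ we have $s\phi^\eps_s=(s/s_\eps)^m(s\phi_s)(s_\eps,z)$. So the quantity in \eqref{err}, computed for $\phi^\eps$, satisfies
\begin{equation}\label{erreps}
\mathcal R^\eps_i(s,z)=(s/s_\eps)^{\lambda_i-m(p_i-1)}\mathcal R_i(s_\eps,z)\le\mathcal R_i(s_\eps,z).
\end{equation}

\subsection{The deficit in a moving frame}
Let $R\ge\Lambda$. The \emph{frame} with initial values $(x_1,t_1,k_1,\theta_1)$ and exponent $\mu$ is given, for $\tau\ge0$, by
\[k=k_1e^{-\tau},\qquad\theta=\theta_1e^{(\mu-1)\tau},\qquad t=t_1+\int_0^\tau\theta,\qquad r_i=R\,(\theta k^{\lambda_i-1})^{1/p_i}.\]
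Then $r_i'/r_i=q_i:=(\mu-\lambda_i)/p_i$. Extend $u$ by zero outside $\Omega_T$ and set
\[U(z,\tau)=k^{-1}u\big(x_1+(r_iz_i)_i,\,t\big),\qquad Y(\tau)=\Y_\eps[U(\cdot,\tau)],\qquad q=\sum_i|q_i| .\]
We only consider $\tau$ for which the support of $\phi^\eps$ corresponds to points of $\Omega_T$. The function $Y$ is continuous.

\begin{proposition}\label{ode}
One can choose $R=\gamma\Lambda$ in {\rm(D), (S1)}, $R=\gamma\Lambda^{p_-/(p_--1)}$ in {\rm(S2)}, and $\omega=1/(\gamma R)\le1$, so that the following holds. For every $\eta>0$, and all $\eps$ small in terms of the data and $\eta$,
\begin{equation}\label{ODE}
Y'\le-\omega\min\{Y,1-Y\}+\iota\frac\omega8Y+\eta+\begin{cases}q\,(1-Y)&\text{if }\mu\ge\lambda_+,\\ q\,Y&\text{if }\mu\le\lambda_-,\end{cases}
\end{equation}
in the sense of distributions.
\end{proposition}

\begin{proof}
Apply Lemma \ref{ent} to $\varphi=(k\prod_ir_i)^{-1}\phi^\eps(\kappa/k,z)$. Let $g(s,z)=\int_s^\infty\phi^\eps$. Since $dt=\theta\,d\tau$ and $k^{\lambda_i}r_i^{-p_i}=R^{-p_i}k/\theta$, we obtain
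\[Y'\le-\int U\phi^\eps-\sum_iq_i\int(g+z_ig_{z_i})-\frac{\mathcal D}{2m}+\gamma\Big(\frac\Lambda R\Big)^{p_-}\sum_i\int_{[U\phi^\eps>0]}\mathcal R_i^\eps .\]
Here all functions are evaluated at $s=U(z,\tau)$, the integrals are in $z$, and
\[\mathcal D=\int_{[U\phi^\eps>0]}|U\phi^\eps_s|\sum_iU^{\lambda_i}\big|R^{-1}(\log U^m)_{z_i}\big|^{p_i}.\]

\emph{The motion of the frame.} If $\mu\le\lambda_-$, then $q_i\le0$ and $z_ig_{z_i}\le0$, so the second term is at most $qY$. If $\mu\ge\lambda_+$, let $\tilde g(s,z)=g(0,z)-g(s,z)=\int_0^s\phi^\eps$. We have $\int(z_ig(0,z))_{z_i}dz=0$ and $z_i\tilde g_{z_i}\le0$. So the second term equals $\sum_iq_i\int(\tilde g+z_i\tilde g_{z_i})\le q(1-Y)$.

\emph{The error term.} Take $R$ so that $\gamma(\Lambda/R)^{p_-}\le\frac12$. By \eqref{err}, \eqref{unif} and \eqref{erreps}, the other three terms add up to at most
\begin{equation}\label{three}
-\frac12\int U\phi-\frac{\mathcal D}{2m}+\gamma\iota\Big(\frac\Lambda R\Big)^{p_-}Y+o(1).
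\end{equation}

\emph{Coercivity.} Fix $h\ge h_0$ with $\int_{[\ell>h]}\rho\le\eta/2$. Let $S=U/\psi$ and $Z=[\ell<h]\cap[\frac14<S<\frac12]$. For small $\eps$, \eqref{chi} shows that on $Z$
\[U\phi\ge\rho/\gamma,\qquad|U\phi^\eps_s|\,U^{\lambda_i}\ge\rho\,\psi^{\lambda_i-1}/\gamma=\rho\,e^{p_i\beta_i\ell}/\gamma .\]
Put $X_i=R^{-1}e^{\beta_i\ell}|(\log U)_{z_i}|$. On $Z$ we have $e^{\beta_i\ell}|S_{z_i}|\le RX_i+1$. Using $X_i\le1+X_i^{p_i}$, we get
\[\int U\phi+\mathcal D\ge\frac1\gamma\int_Z\rho\Big(1+\sum_iX_i\Big)\ge\frac1{\gamma R}\sum_i\int_Z|S_{z_i}|e^{\beta_i\ell}\rho .\]
Apply Lemma \ref{poi} to $f=\min\{1,(2-4S)_+\}$. By \eqref{chi},
\[\Gamma(S)\le2|f-f_0|+\gamma S\chi(S)\ \text{ if }f_0\le\tfrac12,\qquad1-\Gamma(S)\le2|f-f_0|+\gamma S\chi(S)\ \text{ if }f_0>\tfrac12 .\]
Integrating against $\rho$ gives
\[\min\{Y,1-Y\}\le\gamma R\Big(\int U\phi+\mathcal D\Big)+\frac\eta2+o(1).\]
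Inserting this in \eqref{three} yields $\omega=1/(\gamma R)$, with $\gamma$ independent of $R$. In (S2) we also need $\gamma(\Lambda/R)^{p_-}\le\omega/8$, that is, $R^{p_--1}\ge\gamma\Lambda^{p_-}$.
\end{proof}

We now fix $c$ in \eqref{gap} so that $\epsilon_*\le\omega/(16Q)$, and put $\mu_+=\lambda_++\epsilon_*$. Then $q\le\omega/8$ both for $\mu=\mu_+$ and for $\mu=\lambda_-$.

\begin{proposition}\label{core}
There are $C_1,C_2,\tau_2\ge1$, depending only on the data, with the following property. Let $0<\alpha\le\frac12$, with $\alpha=\frac12$ in {\rm(S2)}. Suppose that a frame with $|x_1|_\infty\le3$ and $k_1\le1$ has $\Y[U(\cdot,0)]\le1-\alpha$. Let $\tau_1$ satisfy
\begin{equation}\label{tau}
\tau_1\ge\frac2\omega\log\frac1\alpha+\frac4\omega,\qquad\theta_1k_1^{\lambda_+-1}e^{\epsilon_*\tau_1}\ge C_2,
\end{equation}
and put
\[C_*=\frac{C_1e^{\tau_1}}{k_1},\qquad\Theta=\int_0^{\tau_1}e^{(\mu_+-1)\tau}d\tau+e^{(\mu_+-1)\tau_1}\int_0^{\tau_2}e^{(\lambda_--1)\tau}d\tau .\]
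Then $u(\cdot,t_1+\Theta\theta_1)\ge1/C_*$ a.e. in $K_2^{1/C_*}(0)$, provided $(-L,L)^N\times[t_1,t_1+\Theta\theta_1]\subset\Omega_T$. Here $L$ depends only on the data, $\alpha$, $\tau_1$, $k_1$ and an upper bound for $\theta_1$.
\end{proposition}

\begin{proof}
Let $\nu_1\le\frac12$ be chosen below. Take $\eta=\omega\min\{\alpha,\nu_1\}/16$, and fix a corresponding small $\eps$ with $\Y-\Y_\eps\le\frac18$. The support of $\phi^\eps$ then determines $L$.

\emph{Step 1: a growing frame.} Run the frame with $\mu=\mu_+$. The right-hand side of \eqref{ODE} is at most $-\frac\omega2(1-Y)$ when $\iota=0$ and $\frac12\le Y\le1-\alpha$. It is at most $-\omega/16$ when $\frac14\le Y\le\frac12$. By ODE comparison, $Y(\tau_1)\le\frac14$.

\emph{Step 2: moving the centre.} Choose $h_1>0$ so that translating $\phi$ in $z$ by at most $h_1$ in each coordinate changes it by at most $\frac18$ in $L^1$. We have
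\[r_i(\tau_1)^{p_i}=R^{p_i}\theta_1k_1^{\lambda_+-1}e^{\epsilon_*\tau_1}(C_*/C_1)^{\lambda_+-\lambda_i}.\]
So, if $C_2$ is large in terms of $C_1$ and the data, every $x_0\in K_2^{1/C_*}(0)$ satisfies $|(x_0-x_1)_i|\le h_1r_i(\tau_1)$. Start a new frame from $(x_0,t(\tau_1),k(\tau_1),\theta(\tau_1))$. In it, $Y(0)\le\frac14+\frac18+\frac18=\frac12$.

\emph{Step 3: a shrinking frame.} Run the new frame with $\mu=\lambda_-$. The right-hand side of \eqref{ODE} is at most $-\omega Y/2$ when $\nu_1\le Y\le\frac12$. So $Y\le\nu_1$ on $[\tau_2-1,\tau_2]$, where $\tau_2=1+\frac2\omega\log\frac1{\nu_1}$.

Denote the final values by $k_e,\theta_e,t_e,r_{i,e}$. Then $k_e=k_1e^{-\tau_1-\tau_2}$ and $t_e=t_1+\Theta\theta_1$. For small $\eps$ we have $\phi^\eps\ge1/\gamma$ on $[\frac14,\frac12]\times[-1,1]^N$. On the last unit interval of $\tau$ we have $k\ge k_e$ and $r_{i,e}\le r_i\le e\,r_{i,e}$. Therefore
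\[\big|\{|(x-x_0)_i|<r_{i,e}\ \forall i\}\cap[u(\cdot,t)<k_e/4]\big|\le\gamma\nu_1\prod_ir_{i,e}\qquad\text{for }t_e-\theta_e/\gamma\le t\le t_e .\]
For large $\gamma$, the cylinder of Lemma \ref{DG} with level $k_e/4$, height $\theta_e/\gamma$ and top centre $(x_0,t_e)$ lies in this region. The density of $[u<k_e/4]$ in it is at most $C\nu_1$. Choose $\nu_1=\nu/C$. Then $u(\cdot,t_e)\ge2^{-1/m}k_e/4$ a.e. near $x_0$. This is the claim, with $C_1=2^{2+1/m}e^{\tau_2}$.
\end{proof}

Whatever the value of $\tau_1$, we have
\begin{equation}\label{Th}
\Theta\ge1/e,\qquad\text{and}\qquad\Theta\le2/(1-\lambda_+)\quad\text{if }\lambda_+<1 .
\end{equation}

\subsection{The Degenerate and Supercritical Singular Cases}
Fix $\theta_0>0$ depending only on the data. Use the frames with initial values $(0,0,1,\theta_1)$, where $\theta_0\le\theta_1\le2\theta_0$. By \eqref{hyp}, $U(\cdot,0)\ge1$ on a subset of $[-C,C]^N$ of measure at least $\alpha_0/C$. Hence $\Y[U(\cdot,0)]\le1-\alpha_0/C$.

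So \eqref{tau} holds with $\tau_1=\frac2\omega\log\frac1{\alpha_0}+C$. Proposition \ref{core} gives the theorem with $C_*=C\alpha_0^{-2/\omega}$ and $B=\Theta\theta_0$. If $\lambda_+<1$, then by \eqref{Th} we can make $B$ as small as we wish by decreasing $\theta_0$. \qed

\subsection{The Subcritical Singular Case}
We need a frame that starts with $\Y\le\frac12$, and we find it by a clustering argument. Constants $C'$ may depend on the data and $\alpha_0$.

Let $F(u)=g_1(0)-g_1(u)\le\min\{u,1\}$. By \eqref{en}, with $l=1$ and a cutoff in $x$ only,
\[\int_{(-2,2)^N}F(u(\cdot,t))\ge F(1)\alpha_0-Ct .\]
Hence there are $B,k_1,\alpha_1\in(0,\frac14)$, with $B$ as small as we wish, such that
\[|(-2,2)^N\cap[u(\cdot,t)\ge2k_1]|\ge\alpha_1\qquad\text{for }0\le t\le2B .\]
Let $f=\min\{1,(u/k_1-1)_+\}$, and let $E(t)$ be the energy of $f(\cdot,t)$ on $(-3,3)^N$. With a wider cutoff, \eqref{en} gives $\int_0^{2B}E\le C'$.

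Choose $h_2$ with $\int_{[|z|_\infty>h_2]}\rho\le\frac14$. Then choose $\delta\le B$ with $2h_2R(e\delta k_1^{\lambda_i-1})^{1/p_i}\le1$ for all $i$. Given $t_0\in[B,2B]$ and $J>1$, there is $t_1$ with
\[e^{-J}\delta<t_0-t_1<\delta,\qquad(t_0-t_1)E(t_1)\le C'/J .\]
Put $\theta_1=(t_0-t_1)/\Theta$ and $r_i=R(\theta_1k_1^{\lambda_i-1})^{1/p_i}$. By \eqref{Th} and H\"older's inequality,
\[\sum_ir_i\int_{(-3,3)^N}|f_{x_i}(\cdot,t_1)|\le C'J^{-1/p_+},\]
with $C'$ independent of $\tau_1$.

Tile $\R^N$ by boxes $P$ with half-sides $h_2r_i$. Those that meet $(-2,2)^N$ lie in $(-3,3)^N$. Let $\nu_0=(4(2h_2)^N\max\rho)^{-1}$, and suppose that $f(\cdot,t_1)$ vanishes on a fraction $\nu_0$ of each of them. Summing the Poincar\'e inequality over these boxes gives $\alpha_1\le C'J^{-1/p_+}$. We fix $J$ so large that this is false.

Then some box, with centre $x_1$, satisfies $|P\cap[u(\cdot,t_1)\le k_1]|<\nu_0|P|$. Since $\Gamma(S)=0$ for $S\ge1$, the frame $(x_1,t_1,k_1,\theta_1)$ has $\Y[U(\cdot,0)]\le\frac14+\frac14$. Finally, $\theta_1\ge e^{-J}\delta(1-\lambda_+)/2$. So \eqref{tau} holds for some $\tau_1$ depending only on the data and $\alpha_0$. Proposition \ref{core} gives the bound at time $t_0$, and Theorem \ref{T1} is proved. \qed

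\begin{remark}\label{room}
The proofs in \cite{CHSS} work inside $K_{8r}^{k/C_*}(y)$, while our $L$ may be larger. If the lower bound is only wanted on $K^k_{2r}(y)$, then $K^{k/C_*}_{4r}(y)$ is enough room, with new $C_*$ and $B$. Indeed, $[u(\cdot,s)\ge k]$ has density at least $2^{-N}\alpha_0$ in some cube $K^k_{r/L}(y')$ with $y'\in K_r^k(y)$. Apply Theorem \ref{T1} there. Then apply it a fixed number of further times with the same radius, moving the centre each time within the cube where positivity has been gained.
\end{remark}

\section{Sharpness of the gap}\label{sharp}

We prove Theorem \ref{T2}. Here $Q>1$. If $\lambda_-<\lambda_+/2$, we let $\gamma$ depend on all the exponents. Put
\[\lambda_0=\frac1{Q-1}\sum_i\frac{\lambda_i}{p_i}\ge\lambda_-+\frac{\lambda_-}{Q-1},\qquad\epsilon=\min\{\lambda_+,\lambda_0\}-\lambda_-\ge\frac{\lambda_+-\lambda_-}\gamma .\]
Some open subinterval of $(\lambda_-,\lambda_-+\epsilon)$ of length $\epsilon/N$ contains no $\lambda_i$. Let $I$ and $J$ be the sets of indices $i\ge1$ with $\lambda_i$ below and above it. Both are non-empty, and $\lambda_0$ lies above it. For $\delta>0$ and $x_I\neq0$, define $w(x)>0$ and $P(x)$ by
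\begin{equation}\label{w}
\delta w^{-\lambda_0}+\sum_{i\in J}|\epsilon x_i|^{p_i}w^{-\lambda_i}=\sum_{i\in I}|\epsilon x_i|^{p_i}w^{-\lambda_i}=:P .
\end{equation}
The ratio of the two sides decreases from $\infty$ to $0$ as $w$ increases, and its derivative in logarithmic scales is at most $-\epsilon/N$. So $w$ is well defined and $C^1$, and
\[|(\log w)_{x_i}|\le Np_i\,|\epsilon x_i|^{p_i-1}w^{-\lambda_i}/P .\]
Let $\E$ be the quantity in \eqref{log}, computed for $w$. Since $|\epsilon x_i|^{p_i}w^{-\lambda_i}\le P$, we obtain
\begin{equation}\label{Eb}
0<\E\le\gamma/P,\qquad\text{and so}\qquad|x_i|\le\gamma\epsilon^{-1}w^{\lambda_i/p_i}\E^{-1/p_i}.
\end{equation}

Let $X_i=(\lambda_i-\lambda_0)x_i/p_i$, and let $\Phi_s$ be the flow of $X$. By \eqref{w} and the choice of $\lambda_0$,
\[w\circ\Phi_s=e^sw,\qquad\E\circ\Phi_s=e^{\lambda_0s}\E,\qquad\det D\Phi_s=e^{-\lambda_0s}.\]
Thus the measure $\E\,dx$ is invariant under the flow, so $A=\E X/m$ is divergence free in $[x_I\ne0]$. Moreover, by \eqref{Eb},
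\[A\cdot D\log w^m=\E,\qquad|A_i|\le\gamma\epsilon^{-1}w^{\lambda_i/p_i}\E^{1-1/p_i}.\]
This is \eqref{log} with $\Lambda=\gamma/\epsilon$, \emph{uniformly in $\delta$}.

The set $O=[w<1]=\{\delta+\sum_J|\epsilon x_i|^{p_i}<\sum_I|\epsilon x_i|^{p_i}\}$ has its closure in $[x_I\neq0]$. Let $u_\delta=w$ and $a=A$ in $O$. Elsewhere let $u_\delta=1$ and $a=0$. Then $u_\delta$ is positive and locally Lipschitz in $\R^N$. For $\varphi\ge0$, test $\dv A=0$ with $\varphi\min\{1,j(1-w)_+\}$, use $A\cdot Dw>0$, and let $j\to\infty$. This gives $\int a\cdot D\varphi\ge0$, so $u_\delta$ is a super-solution.

To obtain a Carath\'eodory field that satisfies \eqref{str} for all arguments, use the prototype field outside $O$. For $x\in O$, interpolate between it and $A(x)$ with a cutoff supported close to $(u_\delta(x),Du_\delta(x))$. The conditions are convex in $a$, so this costs at most a factor $4$ in $\Lambda$.

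For every $\delta$ we have $u_\delta=1$ on the open set $\{\sum_I|\epsilon x_i|^{p_i}<\sum_J|\epsilon x_i|^{p_i}\}$. Fix a cube $K^1_r(y)$ in this set, and a point $\bar x$ with $\bar x_J=0\neq\bar x_I$. By \eqref{w}, $u_\delta(\bar x)\to0$ as $\delta\to0$.

Suppose that \eqref{hyp} implied $u\ge k/C_*$ on $K_r^{k/C_*}(y)$, for some $\alpha_0<1$ and $C_*$. A cube $K_r^k$ fills the fraction $\alpha_0$ of $K^k_{\varrho r}$, where $\varrho=\alpha_0^{-1/(p_+Q)}>1$. Iterating, we would get $u_\delta\ge C_*^{-n-1}$ on $K^1_{\varrho^nr}(y)$ for all $n$ and $\delta$. For large $n$ this cube contains $\bar x$, a contradiction. \qed

\section{Local H\"older continuity of stationary solutions}

\subsection{Reducing the oscillation when $Q_*\le1$}
Write $x=(x',x'')$, where $x'$ collects the variables with exponent $p_-$. Write $(-1,1)^N=D'\times D''$ accordingly, and put $Q''=Q_*-1/p_-<1$.

Let $f\in W^{1,\vec p}(D'\times D'')$. On a box in $D''$ with sides $s^{1/p_i}$, the Poincar\'e and H\"older inequalities bound the mean oscillation of $f(x',\cdot)$ by $C\sum_is^{(1-Q'')/p_i}\|f_{x_i}(x',\cdot)\|_{p_i}$. Sum over dyadic $s$ and integrate in $x'$. We find that the slice $f(\cdot,x'')$ is defined for every $x''$ and that, for some $\beta>0$,
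\begin{equation}\label{slice}
\|f(\cdot,x'')-f(\cdot,y'')\|_{L^1(D')}\le C|x''-y''|^\beta\sum_i\|f_{x_i}\|_{p_i}.
\end{equation}

\begin{lemma}\label{jump}
For all $M,\nu'>0$ there is $\varsigma>0$ with the following property. Suppose that $0\le f\le1$ has energy at most $M$, and that $[f(\cdot,0)=0]$ and $[f(\cdot,0)=1]$ both have measure at least $\nu'$. Then $|[0<f(\cdot,0)<1]|\ge\varsigma$.
\end{lemma}

\begin{proof}
Suppose not. By Rellich's theorem and \eqref{slice}, there is then $f\in W^{1,\vec p}$ whose slice $f(\cdot,0)$ is a non-constant characteristic function.

Freeze all the variables $x'$ but one, say $x_1$. For a.e. choice, the resulting function $F(x_1,x'')$ has finite energy. Consider the box
\[P=(a,a+s^{1/p_-})\times\prod_i(-s^{1/p_i},s^{1/p_i}),\]
whose volume is comparable to $s^{Q_*}$, and rescale it to a fixed cube. The energy of $F$ becomes $Cs^{1-Q_*}\int_P\sum_i|F_{x_i}|^{p_i}$. Since $Q_*\le1$, this tends to $0$ with $s$, uniformly in $a$. By \eqref{slice} and the Poincar\'e inequality, so does the mean oscillation of $F(\cdot,0)$ on $(a,a+s^{1/p_-})$.

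Hence the averages of $F(\cdot,0)$ over short intervals avoid the value $\frac12$. By continuity they all lie on one side of it, so $F(\cdot,0)$ is constant. This applies to each variable in $x'$. Thus $f(\cdot,0)$ is constant, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(a)]
Let $0\le u\le1$ solve \eqref{ell} in $(-3,3)^N$. By \eqref{en}, its energy on $(-1,1)^N$ is at most $C$. Replacing $u$ by $1-u$ if necessary, we have $u(\cdot,0)\ge\frac12$ on half of $D'$. By \eqref{slice}, there is $\varrho\in(0,1)$, depending only on the data, such that $u(\cdot,y'')\ge\frac14$ on a quarter of $D'$ whenever $|y''|_\infty\le\varrho$.

Fix such a $y''$. For $k=2^{-j}\le\frac14$, the function
\[u_k(x)=k^{-1}u\big(x',\,y''+(k^{1-p_-/p_i}x_i)_i\big)\]
is a non-negative solution in $(-2,2)^N$, with the same structure constants. By \eqref{en}, $f=\min\{1,(2u_k-1)_+\}$ has energy at most $C$ on $(-1,1)^N$. The sets $[0<f(\cdot,0)<1]=[k/2<u(\cdot,y'')<k]$ are disjoint for different $j$. So Lemma \ref{jump} yields $k_0>0$, depending only on the data, with
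\[|D'\cap[u(\cdot,y'')<k_0]|\le\nu|D'|\qquad\text{for all }|y''|_\infty\le\varrho .\]
Here $\nu$ is the number from Lemma \ref{DG}. Decrease $k_0$ so that $k_0^{1-p_-/p_i}\le\varrho$ whenever $p_i>p_-$. Lemma \ref{DG}, with $\theta=k_0^{2-p_-}$, gives $u\ge k_0/2$ on a fixed neighbourhood of the origin.

Now return to a general bounded solution, and consider the boxes $\{|(x-x_0)_i|<\omega s^{1/p_i}\ \forall i\}$. By scaling, there is $\delta\in(0,1)$ such that if the oscillation is at most $\omega$ on the box with parameters $(\omega,s)$, then it is at most $\omega'=(1-k_0/2)\omega$ on the box with parameters $(\omega',\delta s)$. Iteration gives H\"older continuity.
\end{proof}

\subsection{A discontinuous solution when $Q_*>1$}\label{disc}
Order the variables so that $p_1=p_-$ and $p_2,\dots,p_n$ are the exponents larger than $p_-$. Then $n\ge2$. We work in $\R^n$, with $x=(x_1,y)$. The solution will not depend on the other variables, for which we take $b_i=1$. For $|\kappa|<1$ and $y\neq0$, set
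\[d(\kappa)=1-\kappa^2,\qquad P(\kappa,y)=\sum_{i=2}^n\Big|\frac{y_i}{d(\kappa)}\Big|^{p_i},\qquad H(\kappa,y)=\int_0^\kappa P(\kappa',y)^{1/p_1}d\kappa' .\]
Let $q=\min_{2\le i\le n}p_i>p_1$. For $|\kappa'|\le|\kappa|$ we have $P(\kappa',y)\le(d(\kappa)/d(\kappa'))^qP(\kappa,y)$. Also $|P_{y_i}|\le p_iP^{1-1/p_i}/d$, and $\int_0^{|\kappa|}d^{-a}\le Cd(\kappa)^{1-a}$ for $a>1$. It follows that $H(\cdot,y)$ is an increasing bijection onto $\R$, and that
\[|H|\le Cd\,P^{1/p_1},\qquad|H_{y_i}|\le CP^{1/p_1-1/p_i}.\]

Define $w\in C^1([y\neq0])$ by $H(w(x),y)=x_1$. From now on, evaluate $d$ and $P$ at $\kappa=w(x)$. For all $i\le n$,
\begin{equation}\label{wb}
w_{x_1}=P^{-1/p_1},\qquad|w_{x_i}|\le CP^{-1/p_i},\qquad|x_i|\le Cd\,P^{1/p_i}.
\end{equation}
The last bound gives
\begin{equation}\label{int}
\frac1P\le\frac1{dP}\le\frac C{\sum_i|x_i|^{p_i}}\in L^1_{loc}(\R^n),\qquad\text{because }\sum_{i\le n}\frac1{p_i}=Q_*>1 .
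\end{equation}
Setting $w=\operatorname{sign}x_1$ on the axis $[y=0]$ makes $w$ continuous, and hence locally Lipschitz, away from the origin. So $w\in W^{1,\vec p}_{loc}(\R^n)$. Moreover, $w$ is invariant under the dilations $x_i\mapsto s^{1/p_i}x_i$. Therefore $[w>\frac12]$ and $[w<-\frac12]$ have positive measure in every neighbourhood of $0$.

We next construct the flux. In the variables $(\kappa,y)$, let
\[J=P^{\frac1{p_1}-1},\qquad J_i=-\frac{y_i\,\partial_\kappa J}{p_i(Q_*-1)}\quad(i\ge2).\]
The function $\partial_\kappa J$ is homogeneous of degree $1/p_1-1$ under the dilations of $y$. So Euler's identity gives $\partial_\kappa J+\sum_{i\ge2}\partial_{y_i}J_i=0$. Define $A_i=P^{-1/p_1}J_i$ for $i\ge2$, and define $A_1$ by
\[A\cdot Dw=1/P .\]
Let $\varphi(x)=\tilde\varphi(w(x),y)$ be compactly supported in $[y\ne0]$. Since $dx=P^{1/p_1}d\kappa\,dy$,
\[\int A\cdot D\varphi\,dx=\iint\Big(J\tilde\varphi_\kappa+\sum_{i\ge2}J_i\tilde\varphi_{y_i}\Big)d\kappa\,dy=0 .\]
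From $|\partial_\kappa J|\le CJ/d$ and \eqref{wb} we get
\[|A_i|\le\frac{C|y_i|}{dP}\quad(i\ge2),\qquad|A_i|\le CP^{\frac1{p_i}-1}\quad(i\ge1).\]
Let $\xi_s$ be a cutoff of the axis, taken as a fixed smooth function of $s^{-1}\sum_{i\ge2}|y_i|^{p_i}$. Then $|A\cdot D\xi_s|\le C/(dP)$, on a set that shrinks to the axis as $s\to0$. By \eqref{int}, $\dv A=0$ in all of $\R^n$.

Thus $w$ is a bounded discontinuous solution of an equation of type \eqref{ell}. It remains to make the coefficients diagonal.

\subsection{Diagonal coefficients}
We use convex integration for pairs consisting of a gradient and a divergence-free field, as in \cite{AFS}. The underlying lamination idea goes back to \cite{MS}.

\begin{lemma}\label{ci}
For $n\ge2$ and $M\ge1$ there is $M'$ with the following property. Let $O\subset\R^n$ be bounded and open. Let $v\in C^1(O)$ and $A\in C(O;\R^n)$, and let $E,l_i,\eta$ be positive continuous functions on $O$ with
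\[A\cdot Dv=E,\qquad|v_{x_i}|\le Ml_i,\qquad|A_i|\le ME/l_i .\]
Then there are $v^j\in v+C_c^\infty(O)$ and $A^j\in A+C_c^\infty(O;\R^n)$ such that
\[\dv(A^j-A)=0,\qquad|v^j-v|\le\eta,\qquad|v^j_{x_i}|\le M'l_i,\qquad|A^j_i|\le M'E/l_i .\]
At a.e. point the sequence $(v^j,Dv^j,A^j)$ is eventually constant, with $A_i^jv^j_{x_i}\ge E/M'$ for every $i$.
\end{lemma}

\begin{proof}
Let $\mathcal G=\{(\xi,a):|\xi_i|,|a_i|<M'\text{ and }\xi_ia_i>1/M'\text{ for all }i\}$. Let $\mathcal U$ be the union of all segments with endpoints in $\mathcal G$ whose direction $(\bar\xi,\bar a)$ satisfies $\bar\xi\cdot\bar a=0$. Both sets are open and increase with $M'$.

Given $(\xi,a)$ with $\xi\cdot a=1$, choose $c_i>0$ with $\sum c_i=1$ and $c_i\neq2\xi_ia_i$. On the curve $\bar\xi_i\bar a_i=c_i-\xi_ia_i$, the infimum of $|\xi_i\bar a_i+a_i\bar\xi_i|$ is
\[2\sqrt{(\xi_ia_i(c_i-\xi_ia_i))_+}<c_i .\]
So we can choose $(\bar\xi,\bar a)$ with $\bar\xi\cdot\bar a=0$ and $(\xi_i\pm\bar\xi_i)(a_i\pm\bar a_i)>0$ for all $i$. By compactness, for large $M'$ the normalised pair $Z=(v_{x_i}/l_i,\ A_il_i/E)_i$ takes its values in $\mathcal U$.

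Fix $x^0\in O$, and write $Z(x^0)=\vartheta Z^++(1-\vartheta)Z^-$ on such a segment, with $0<\vartheta<1$. Undoing the normalisation at $x^0$ turns $Z^+-Z^-$ into a pair $(\bar\xi,\bar A)$ with $\bar\xi\cdot\bar A=0$. Take a unit vector $\mathsf n\perp\bar A$ with $\bar\xi=|\bar\xi|\mathsf n$. Take a smooth periodic $h$ with $-\vartheta\le h'\le1-\vartheta$, such that $h'$ equals one of these bounds on most of a period. On a small cube $D$ centred at $x^0$, let
\[g=\Xi^{-1}\zeta(x)\,h(\Xi\,\mathsf n\cdot x),\]
where $\Xi$ is large and $\zeta\in C_c^\infty(D;[0,1])$ equals $1$ on most of $D$. Add $|\bar\xi|g$ to $v$, and add the divergence-free field $(\mathsf n\cdot Dg)\bar A-(\bar A\cdot Dg)\mathsf n$ to $A$.

The new $Z$ is uniformly close to $Z(x^0)+\zeta h'(Z^+-Z^-)$, which lies on the segment. Hence it stays in $\mathcal U$, and it lies in $\mathcal G$ on a compact set of measure at least $|D|/2$. The change in $v$ is as small as we wish.

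By Vitali's theorem, finitely many disjoint cubes of this kind cover half of $O$. Modify $(v,A)$ on them, and remove the resulting compact sets. Repeat on the remaining open set, changing $v$ by at most $2^{-j}\eta$ at step $j$. The measure left after $j$ steps is at most $(3/4)^j|O|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(b)]
Apply Lemma \ref{ci} to the pair $(w,A)$ of Section \ref{disc} on $(-1,1)^n\cap[y\ne0]$, with $E=1/P$, $l_i=P^{-1/p_i}$ and $\eta=\frac14$. By \eqref{int} and dominated convergence, the limits $\tilde w,\tilde A$ satisfy $\tilde w\in W^{1,\vec p}$, $\tilde A_i\in L^{p_i'}$ and $\dv\tilde A=0$ in $(-1,1)^n$.

Almost everywhere, $\tilde w_{x_i}$ and $\tilde A_i$ have the same sign. Their moduli are comparable to $l_i$ and to $E/l_i=l_i^{p_i-1}$, respectively. So
\[b_i=\tilde A_i\big/\big(|\tilde w_{x_i}|^{p_i-2}\tilde w_{x_i}\big)\]
is bounded between positive constants. Since $|\tilde w-w|\le\frac14$, the function $u=3+\tilde w$ has essential oscillation at least $\frac12$ in every neighbourhood of the origin.
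\end{proof}

\begin{remark}
Lemma \ref{ci} also applies in Section \ref{sharp}, on the intersection of $O$ with any cube. Take $v=u_\delta^m$, $E=W$, $l_i=(Wu_\delta^{-(m_i-m)(p_i-1)})^{1/p_i}$ and $\eta=v/2$. This gives the same failure of expansion of positivity for
\[u_t=\sum_i\big(b_i(x)u^{(m_i-1)(p_i-1)}|u_{x_i}|^{p_i-2}u_{x_i}\big)_{x_i},\]
with bounds on the $b_i$ independent of $\delta$ and of the cube. We do not claim the optimal ellipticity ratio for this version.
\end{remark}

\end{document}
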